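\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\usepackage[top=1in,bottom=1.25in,left=1.25in,right=1.25in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{hyp}[definition]{Hypothesis}
\newtheorem{remark}[definition]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
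\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bH}{\mathbf H}
\newcommand{\bW}{\mathbf W}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}

\title[Tate--Shafarevich groups without cotorsion hypotheses]{On Tate--Shafarevich groups and Mordell--Weil ranks of non-ordinary abelian varieties of $\mathrm{GL}_2$-type over $\mathbb Z_p$-extensions without cotorsion hypotheses}
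\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be the abelian variety attached to a weight two newform with trivial nebentype. Let $p$ be an odd prime of good reduction such that $a_p$ is non-zero and lies in a prime $v\mid p$ of the Hecke field. Let $K$ be a number field in which $p$ splits completely. We prove that if $[K:\QQ]$ is odd, then the $v$-primary Tate--Shafarevich group of $A$ grows at least exponentially in \emph{every} $\Zp$-extension of $K$ that is totally ramified above $p$. We also prove Mazur's conjecture on the finite generation of the Mordell--Weil group over the cyclotomic $\Zp$-extension for a class of dihedral fields $K$, including totally real ones. We assume neither that a Selmer group is cotorsion nor that a Tate--Shafarevich group is finite, and the rank of $A(K)$ is arbitrary. The proofs rest on the Zariski density of the local conditions at finite order characters. Together with global duality, it shows that rank growth produces an isotropic subspace for a Hermitian form of dimension $[K:\QQ]$.
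\end{abstract}

\maketitle

\section{Introduction}

Let $K_\infty/K$ be a $\Zp$-extension of a number field, with layers $K_n$. Iwasawa \cite{Iwa73} proved that the exponent of $p$ in the class number of $K_n$ is eventually of the form $\mu p^n+\lambda n+\nu$. Mazur \cite{Maz72} began the parallel study of the groups $A(K_n)$ and $\Sha(A/K_n)$ for an abelian variety $A$. At ordinary primes he showed that both are governed by a Selmer group over $K_\infty$, provided that this group is cotorsion over the Iwasawa algebra. His work led to the conjecture that $A(K_\infty)$ is finitely generated whenever $K_\infty/K$ is cyclotomic. For modular $A$ and abelian $K/\QQ$, this follows from theorems of Kato \cite{Kat04} and Rohrlich \cite{Roh84}. For non-abelian $K$ it is open in general, and so is the corresponding non-vanishing of twisted $L$-values.

At non-ordinary primes one expects $\Sha(A/K_n)[p^\infty]$ to grow rapidly for local reasons. Over the cyclotomic $\Zp$-extension of $\QQ$, this was established by Kurihara \cite{Kur02}, Kobayashi \cite{Kob03}, Perrin-Riou \cite{Per03}, Pollack \cite{Pol05} and Sprung \cite{Spr13}. Iovita and Pollack \cite{IP06} considered general $\Zp$-extensions of fields in which $p$ splits completely. Cyclotomic towers over more general fields were studied by Lei--Ponsinet \cite{LP20} and Lei--Lim \cite{LL22}. Most recently, I\c{s}\i k and Lei \cite{IL25} treated abelian varieties of $\GL_2$-type in the setting of Iovita and Pollack, allowing $a_p\neq0$.

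Over a general base field, these results assume that suitable Selmer groups are trivial, have bounded corank, or are cotorsion. No method is known for verifying such hypotheses in general, and they cannot simply be omitted. In an anticyclotomic tower, Heegner points may account for the whole corank of the Selmer group, and the Tate--Shafarevich group is then cotorsion, as \c{C}iperiani showed in \cite{Cip09}.

The purpose of this article is to show that, when $a_p\ne0$, a purely local obstruction limits the growth of the rank. It yields unconditional results on both questions.

\subsection{Statement of the main theorems}
Let $f=\sum a_nq^n$ be a newform of weight two, level $N$ and trivial nebentype, with Hecke field $F$. Let $A/\QQ$ be an abelian variety in the associated isogeny class on which $\cO_F$ acts. Fix an odd prime $p\nmid N$ and a prime $v\mid p$ of $F$. We write $\cO$ for the ring of integers of $F_v$, $\varpi$ for a uniformizer and $\FF$ for the residue field. Let $T$ be the $v$-adic Tate module of $A$, and put $V=T\otimes\Qp$. The following two hypotheses are in force throughout.

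\begin{hyp}\label{hyp:ap}
The coefficient $a_p$ is non-zero and belongs to $v$.
\end{hyp}

\begin{hyp}\label{hyp:split}
Put $d=[K:\QQ]$. There are $d$ distinct primes $\fp_1,\dots,\fp_d$ of $K$ above $p$, and all of them are totally ramified in $K_\infty$.
\end{hyp}

The second hypothesis is that of \cite{IP06,IL25}. Nothing is required at the other primes of $F$ above $p$.

Fix a topological generator $\gamma$ of $\Gamma=\Gal(K_\infty/K)$, and write $\Lambda=\cO[[\Gamma]]=\cO[[X]]$ with $X=\gamma-1$. Let $\Sigma$ be the set of places of $K$ dividing $Np\infty$, and let $G_\Sigma(K_n)$ be the Galois group of the maximal extension of $K_n$ unramified outside $\Sigma$. Set
\[
\bH^i=\varprojlim_n H^i(G_\Sigma(K_n),T),\qquad r=\rank_\Lambda\bH^2,\qquad q_n=\left\lfloor\frac{p^n}{p+1}\right\rfloor .
\]
The weak Leopoldt conjecture predicts that $r=0$, but we do not assume it. Let $\Sel_v(A/K_n)$ be the $v^\infty$-Selmer group. Let $\Sha_n$ be the quotient of $\Sha(A/K_n)[v^\infty]$ by its maximal divisible subgroup; it is a finite $\cO$-module.

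\begin{thmx}\label{thmA}
There are integers $s$ and $t$ with
\[
0\le s\le d/2,\qquad t\ge\lceil d/2\rceil-s,
\]
for which the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The difference $\corank_\cO\Sel_v(A/K_n)-(r+s)p^n$ is constant for $n\gg0$.
\item We have $\corank_\Lambda\Sha(A/K_\infty)[v^\infty]\ge t$, and
\[
\dim_\FF\Sha_n[\varpi]\ge t\,q_n-O(1).
\]
\item If $s=0$, then $t=d$ and $\rank A(K_n)$ is bounded.
\end{enumerate}
In particular, if $[K:\QQ]$ is odd, then $\Sha(A/K_\infty)[v^\infty]$ is not $\Lambda$-cotorsion and
\[
\dim_\FF\Sha_n[\varpi]\ge\frac{p^n}{p+1}-O(1).
\]
\end{thmx}

A finite group is called \emph{generalized dihedral of type $m$} if it has the form $H\rtimes\langle\tau\rangle$, where $H$ is abelian of exponent $m$, and $\tau$ has order two and acts on $H$ by inversion.

\begin{thmx}\label{thmB}
Let $K/\QQ$ be a Galois extension in which $p$ splits completely, with generalized dihedral group of type $m$. Suppose that some element of $\Gal(F_v(\mu_m)/F_v)$ acts on $\mu_m$ by inversion. Let $K_\infty$ be the cyclotomic $\Zp$-extension of $K$. Then $A(K_\infty)$ is finitely generated, and $\dim_\FF\Sha_n[\varpi]\ge d\,q_n-O(1)$.
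\end{thmx}

\begin{remark}
If $F_v=\Qp$, the condition on $m$ says that $-1$ is a power of $p$ modulo the prime-to-$p$ part of $m$. For $p=3$ it holds for every $m\le7$. For example, the curve $y^2+y=x^3-x$ has $a_3=-3$. Its Mordell--Weil group is therefore finitely generated over the cyclotomic $\ZZ_3$-extension of every dihedral field of degree at most $14$ in which $3$ splits completely. The field may be totally real. No Euler system and no $L$-value is used for the two-dimensional representations of $\Gal(K/\QQ)$.
\end{remark}

\begin{remark}
Theorem~\ref{thmA} gives exponential growth unless $s=d/2$. This exceptional value does occur. If $K$ is imaginary quadratic, $K_\infty$ is anticyclotomic and the Heegner hypothesis holds, then the rank is unbounded by \cite{Cor02,Vat03}, so $s=1$ by (iii).
\end{remark}

\begin{remark}
We describe the argument. At a character $\chi$ of $\Gamma$, the local points at $\fp_i$ form a line $L_\chi$ in a plane. In the coordinates given by the signed Coleman maps, this line does not depend on $i$. The works cited above use the valuations of its two coordinates. We prove instead that the lines $L_\chi$ satisfy no algebraic equation over $\Lambda$. So if the global cohomology meets the local condition for infinitely many $\chi$, it meets the condition attached to \emph{every} line. Applying the reciprocity law to the classes belonging to two different lines produces a totally isotropic subspace in a $d$-dimensional Hermitian space. Such a subspace has dimension less than $d/2$ when $d$ is odd, and it must vanish when the form is anisotropic.
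\end{remark}

\subsection{Organization}
Section~\ref{sec:points} constructs local points, following \cite{Kob03,IP06,IL25}. We include the proofs because only the $v$-part of $A$ is assumed to be non-ordinary. Section~\ref{sec:coleman} recalls the signed Coleman maps of \cite{Spr12,BBL24}. The density theorem is proved in Section~\ref{sec:density}, and the isotropic subspace is constructed in Section~\ref{sec:selmer}. Sections~\ref{sec:A} and~\ref{sec:B} contain the proofs of Theorems~\ref{thmA} and~\ref{thmB}. The results that we quote from Honda theory and from transcendence theory are stated in Appendix~\ref{app}.

\subsection{Outlook}
Several questions remain open. We do not prove that $r=0$, and we obtain a lower bound for $\Sha_n$ rather than an exact formula. Our method does not apply when $a_p=0$, since the lines $L_\chi$ are then the two coordinate axes; for elliptic curves this restricts us to $p=3$. Finally, we compute the Hermitian form only for the cyclotomic tower. An explicit reciprocity law should determine it in general, and should allow the splitting condition on $p$ to be weakened.

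\section{Local points over Lubin--Tate extensions}\label{sec:points}

In Sections~\ref{sec:points}--\ref{sec:density}, $k_\infty=\bigcup k_n$ is a totally ramified $\Zp$-extension of $\Qp$ whose Galois group is identified with $\Gamma$. We write $a=a_p$ and $G_n=\Gal(k_n/\Qp)$. Put $\omega_n=(1+X)^{p^n}-1$ and, for $n\ge1$, $\Phi_n=\omega_n/\omega_{n-1}$.

Fix an embedding $F_v\subset\Qpb$. A \emph{character} always means a finite order character $\chi:\Gamma\to\Qpb^\times$. We write $g(\chi)$ for the value of a power series $g$ at $X=\chi(\gamma)-1$, and $M_\chi=M\otimes_{\Lambda,\chi}\Qpb$ for a $\Lambda$-module $M$. \emph{Almost all} means all but finitely many. A non-zero element of $\Lambda$ is non-zero at almost all $\chi$. The field of fractions of $\Lambda$ is denoted by $\cQ$.

Since $a\in\varpi\cO$, the representation $T/\varpi T$ of $G_{\Qp}$ is absolutely irreducible \cite[Theorem~2.6]{Edi92}. In particular,
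\begin{equation}\label{eq:notors}
A(L)[v^\infty]=0\quad\text{for every abelian extension }L/\Qp .
\end{equation}
Let $\cF$ be the formal group over $\Zp$ with $\cO$-action given by Theorem~\ref{thm:honda}. We write $\cF(L)$ for its points in the maximal ideal of a finite extension $L/\Qp$.

\begin{lemma}\label{lem:tate}
The Tate module of $\cF$ is isomorphic to $T$ as an $\cO[G_{\Qp}]$-module.
\end{lemma}

\begin{proof}
The $v$-part of $H^1_{\rm dR}(A/\Qp)$ is a plane over $F_v$ whose Hodge filtration is a line. By the Eichler--Shimura relation, the crystalline Frobenius is a root of $x^2-ax+p$. Both roots of this polynomial have valuation strictly between $0$ and $1$. By weak admissibility, the Hodge line is therefore not stable under Frobenius. Hence this filtered module is isomorphic to the one in Theorem~\ref{thm:honda}(ii), and the rational Tate modules are isomorphic. All stable lattices in $V$ are homothetic, because $T/\varpi T$ is irreducible.
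\end{proof}

Let $L/\Qp$ be finite abelian. By \cite[Examples~3.10.1 and~3.11]{BK90}, the Kummer maps identify both $\cF(L)$ and the $v$-adic completion of $A(L)$ with $H^1_f(L,T)$. This is a free $\cO$-module of rank $[L:\Qp]$. The logarithm embeds it in $F_v\otimes_{\Qp}L$, and we identify it with its image. Thus $\cF(\Qp)=p\cO$.

Choose a uniformizer $\pi$ of $\Qp$ that is a universal norm from $k_\infty$. As in \cite{IP06}, put
\[
\ff(Y)=\pi Y+\sum_{i=2}^p\binom pi Y^i .
\]
Choose $e_n\in\Qpb$ with $e_n=0$ for $n\le0$, $e_1\neq0$ and $\ff(e_n)=e_{n-1}$. Let $L_n=\Qp(e_n)$. By Lubin--Tate theory, $e_n$ is a uniformizer of $L_n$ for $n\geq 1$, and $k_n$ is the subfield of $L_{n+1}$ fixed by $\Delta=\mu_{p-1}$. For $n\ge2$, the minimal polynomial of $e_n$ over $L_{n-1}$ is $\ff(Y)-e_{n-1}$, and the different of $L_n/L_{n-1}$ is $(p)$. Therefore
\begin{equation}\label{eq:traces}
\Tr_{L_n/L_{n-1}}e_n=-p,\qquad \Tr_{L_n/L_{n-1}}\cO_{L_n}= p\cO_{L_{n-1}}\qquad(n\ge2).
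\end{equation}

\begin{lemma}\label{lem:curves}
For each $h\in Y\cO[[Y]]$ there is a unique $g_h\in YF_v[[Y]]$ with
\begin{equation}\label{eq:gh}
p\,g_h-a\,g_h\circ\ff+g_h\circ\ff\circ\ff=p\,h .
\end{equation}
For $n\ge1$ we have $\cF(L_n)=\{g_h(e_n):h\in Y\cO[[Y]]\}$.
\end{lemma}

\begin{proof}
The operator on the left of \eqref{eq:gh} is triangular, with non-zero diagonal entries $p-a\pi^j+\pi^{2j}$ for $j\ge1$. This gives the first assertion.

Let $\psi$ be either $\ff(Y)$ or $Y^p$. Consider the following condition on $g\in YF_v[[Y]]$:
\[
pg-a\,g\circ\psi+g\circ\psi\circ\psi\in p\cO[[Y]].
\]
We have $p\mid\psi'$ and $p^2\mid(\psi\circ\psi)'$. Differentiating and dividing by $p$ gives $(1-U)g'\in\cO[[Y]]$, where the operator $U$ preserves the ideals $(Y^j)$ and maps $\cO[[Y]]$ into $\varpi\cO[[Y]]$. Hence $g'\in\cO[[Y]]$. By Taylor's formula, $g(y_1)\equiv g(y_2)\bmod p$ whenever $y_1\equiv y_2\bmod p$ in $Y\Zp[[Y]]$. So the condition is the same for the two choices of $\psi$.

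By Theorem~\ref{thm:honda}(i), the $g_h$ are therefore exactly the logarithms of the elements of $\cF(Y\Zp[[Y]])$. Evaluation at $e_n$ maps $Y\Zp[[Y]]$ onto the maximal ideal of $L_n$, and the second assertion follows.
\end{proof}

Evaluating \eqref{eq:gh} at $e_n$ gives
\begin{equation}\label{eq:rec}
p\,g_h(e_n)-a\,g_h(e_{n-1})+g_h(e_{n-2})=p\,h(e_n).
\end{equation}
Consequently, for $n\ge2$,
\begin{equation}\label{eq:trg}
\Tr_{L_n/L_{n-1}}g_h(e_n)=\Tr_{L_n/L_{n-1}}h(e_n)+a\,g_h(e_{n-1})-g_h(e_{n-2}).
\end{equation}

\begin{prop}\label{prop:points}
There are points $d_n\in\cF(k_n)$, for $n\ge0$, such that for every $n\ge1$:
\begin{enumerate}[label=(\roman*)]
\item $\Tr_{k_{n+1}/k_n}d_{n+1}=a\,d_n-d_{n-1}$;
\item the image of $d_n$ in $\cF(k_n)_\chi$ is non-zero for every $\chi$ of order $p^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $h=Y$, and put $c_n=p/(1+p-a)+g_Y(e_n)\in\cF(L_n)$. By \eqref{eq:traces} and \eqref{eq:trg}, we have $\Tr_{L_n/L_{n-1}}c_n=ac_{n-1}-c_{n-2}$ for $n\ge2$. So (i) holds for $d_n=\Tr_{L_{n+1}/k_n}c_{n+1}$.

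By \eqref{eq:rec}, $d_n$ is congruent to $\beta=\Tr_{L_{n+1}/k_n}e_{n+1}$ modulo $F_v\otimes k_{n-1}$. We have $\Tr_{k_n/k_{n-1}}\beta=-p(p-1)$. If $\beta$ belonged to $k_{n-1}$, it would equal the unit $1-p$, whereas it lies in the maximal ideal. Thus $\beta$ is non-zero in the quotient space $k_n/k_{n-1}$. This quotient is the simple $\Qp[G_n]$-module $\Qp[X]/(\Phi_n)$, so $\beta$ generates it. This proves (ii).
\end{proof}

\begin{prop}\label{prop:trace}
For $n\ge2$, we have $\Tr_{k_n/k_{n-1}}\cF(k_n)\subset\varpi\cF(k_{n-1})+\cF(k_{n-2})$. Consequently:
\begin{enumerate}[label=(\roman*)]
\item $\varprojlim_n\cF(k_n)=0$, the limit being taken along the trace maps;
\item $X^{p^n-q_n}$ annihilates $\cF(k_n)/\varpi$ for every $n\geq 0$.
\end{enumerate}
\end{prop}

\begin{proof}
An element of $\cO\otimes\cO_{L_n}$ has the form $c+h(e_n)$ with $c\in\cO$ and $h\in Y\cO[[Y]]$. So \eqref{eq:rec} shows that $p(\cO\otimes\cO_{L_n})\subset\varpi\cF(L_n)+\cF(L_{n-1})$. By \eqref{eq:traces}, \eqref{eq:trg} and Lemma~\ref{lem:curves}, the trace of $\cF(L_{n+1})$ lies in the same module. Projecting to the $\Delta$-invariants gives the first assertion.

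It follows that $\Tr_{k_n/k_{n-2}}\cF(k_n)\subset\varpi\cF(k_{n-2})$, which implies (i). It also follows that $\Phi_n\cF(k_n)\subset\varpi\cF(k_n)+\cF(k_{n-2})$. By induction, $\cF(k_n)/\varpi$ is killed by
\[
X\prod_{\substack{1\le j\le n\\ j\equiv n\bmod 2}}\Phi_j\equiv X^{p^n-q_n}\pmod p .\qedhere
\]
\end{proof}

Let $W=\varprojlim H^1(k_n,T)$. By \eqref{eq:notors}, local duality and the Euler characteristic formula, $W$ is free of rank two over $\Lambda$ and $W/\omega_nW=H^1(k_n,T)$. Here and below, duality is taken with respect to a fixed isomorphism $\bigwedge^2_\cO T\cong\cO(1)$ of $G_\QQ$-modules.

\begin{corollary}\label{cor:kummer}
Every class in $H^1(k_\infty,A[v^\infty])$ that is killed by $\fa_n:=(\varpi,X^{q_n})$ lies in the Kummer image of $\cF(k_n)\otimes_\cO F_v/\cO$.
\end{corollary}

\begin{proof}
The $\varpi$-torsion $S$ of $H^1(k_\infty,A[v^\infty])$ is dual to $W/\varpi W$, so it is cofree of corank two over $\FF[[X]]$. By \eqref{eq:notors}, the Kummer map embeds $\cF(k_n)/\varpi$ in $S$. Hence $\cF(k_n)/\varpi\cong\FF[X]/(X^\alpha)\oplus\FF[X]/(X^\beta)$ with $\alpha+\beta=p^n$. Proposition~\ref{prop:trace}(ii) gives $\alpha,\beta\le p^n-q_n$, so $\alpha,\beta\ge q_n$. The $X^{q_n}$-torsion of $\cF(k_n)/\varpi$ thus has dimension $2q_n$, and it equals $S[X^{q_n}]$.
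\end{proof}

\section{Signed Coleman maps}\label{sec:coleman}

Let $\langle\ ,\ \rangle_n$ be the local Tate pairing on $H^1(k_n,T)$. It is symmetric and perfect, and $\cF(k_n)$ is its own annihilator. Let $\iota$ be the involution of $\Lambda$ and of $\cQ$ induced by $\gamma\mapsto\gamma^{-1}$. The formula
\[
[x,y]=\varprojlim_n\sum_{\sigma\in G_n}\langle x_n,\sigma y_n\rangle_n\,\sigma
\]
defines a perfect pairing $W\times W\to\Lambda$. It is Hermitian: it is linear in $x$, and $[y,x]=[x,y]^\iota$. For each $\chi$ it specializes to a perfect pairing $W_\chi\times W_{\chi^{-1}}\to\Qpb$. If $\chi$ factors through $G_n$, we write $W^f_\chi\subset W_\chi$ for the line $\cF(k_n)_\chi$, which does not depend on $n$. Its annihilator is $W^f_{\chi^{-1}}$.

For $z\in W$, define
\[
P_n(z)=\sum_{\sigma\in G_n}\langle z_n,\sigma d_n\rangle_n\,\sigma\in\Lambda/(\omega_n).
\]
Proposition~\ref{prop:points}(i) gives
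\begin{equation}\label{eq:P}
P_{n+1}\equiv aP_n-\Phi_nP_{n-1}\pmod{\omega_n}\qquad(n\ge1).
\end{equation}
We use the matrices
\[
\cC_n=\begin{bmatrix}a&1\\-\Phi_n&0\end{bmatrix},\qquad\cH_n=\cC_n\cdots\cC_1,
\]
and we write $h_n$ for the first row of $\cH_n$.

\begin{definition}
Let $\chi$ have order $p^n>1$. Then $\cH_{n-1}(\chi)$ is invertible, so $h_n(\chi)\ne0$, while the second row of $\cH_n(\chi)$ vanishes. We define the line
\[
L_\chi=\ker\cH_n(\chi)=\ker h_n(\chi)\subset\Qpb^{\,2}.
\]
\end{definition}

For $j>n$, the matrix $\cC_j(\chi)$ is equal to the invertible matrix $C=\left[\begin{smallmatrix}a&1\\-p&0\end{smallmatrix}\right]$. Thus $L_\chi=\ker\cH_j(\chi)$ for all $j\ge n$. Note that $L_\chi$ depends only on $a$ and $\chi(\gamma)$, and not on the tower $k_\infty$.

\begin{theorem}\label{thm:col}
There is a unique $\Lambda$-linear map $\Col=(\Col^\sharp,\Col^\flat):W\to\Lambda^2$ with
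\begin{equation}\label{eq:col}
\cH_n\Col(z)\equiv\begin{bmatrix}P_n(z)\\-\Phi_nP_{n-1}(z)\end{bmatrix}\pmod{\omega_n}\qquad(n\ge1).
\end{equation}
It induces an isomorphism $W\otimes_\Lambda\cQ\cong\cQ^2$. For almost all $\chi$, it induces an isomorphism $W_\chi\cong\Qpb^{\,2}$ that carries $W_\chi^f$ to $L_\chi$.
\end{theorem}

\begin{proof}
The construction is Sprung's \cite{Spr12}; see also \cite{BBL24}. Fix $z$, and choose lifts $\tilde P_n\in\Lambda$ of the $P_n(z)$. Let $S_n\subset\Lambda^2$ be the set of solutions of the $n$-th congruence \eqref{eq:col}. Since $\det\cH_n=\omega_n/X$, this set is either empty or a coset of $X\adj(\cH_n)\Lambda^2$. These submodules decrease to zero, because $\cC_{j+1}\cC_j\equiv0$ modulo $(\varpi,X)$.

The right-hand side of the $(n+1)$-st congruence is $\cC_{n+1}y_n$, where $y_n=(\tilde P_n,\tilde P_{n+1}-a\tilde P_n)^{\mathsf T}$. In particular $y_0\in S_1$. If $y\in S_n$, then \eqref{eq:P} gives $y_n=\cH_ny+\omega_nw$ for some $w\in\Lambda^2$, and $y+X\adj(\cH_n)w$ lies in $S_n\cap S_{n+1}$. So the $S_n$ are non-empty and nested. They meet in a single point, which we call $\Col(z)$. Linearity follows from uniqueness.

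Let $\chi$ have order $p^n>1$. The functional $z\mapsto P_n(z)(\chi)=h_n(\chi)\Col(z)(\chi)$ on $W_\chi$ is the pairing with the image of $d_n$ in $W^f_{\chi^{-1}}$. By Proposition~\ref{prop:points}(ii), its kernel is $W_\chi^f$.

Suppose that $\Col(z)=0$. Then $Xz$ specializes into $W^f_\chi$ for every $\chi$, so $Xz\in\varprojlim\cF(k_n)=0$. Hence $\Col$ is injective, and its determinant is non-zero. The remaining assertions follow.
\end{proof}

\section{Zariski density of the local conditions}\label{sec:density}

This is the only section in which we use the condition $a\neq0$. For $c\in\Zp$, let $[c]$ be the substitution $X\mapsto(1+X)^c-1$, and put $\varphi=[p]$. Then $([c]g)(\chi)=g(\chi^c)$ and
\begin{equation}\label{eq:frob}
\cH_{n+1}=\varphi(\cH_n)\,\cC_1 .
\end{equation}
In the next lemma, $M$ is a form of the logarithmic matrix of \cite{Spr12,LLZ10}, and the matrices $R_c$ are a form of the Galois action on the Wach modules of \cite{BLZ04}.

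\begin{lemma}\label{lem:M}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The matrices $C^{-n}\cH_n$ converge to a matrix $M$ of analytic functions on the open unit disc. We have $M(0)=I$, and $M(\chi)=C^{-n}\cH_n(\chi)$ if $\chi$ has order $p^n$.
\item For every $c\in\Zp^\times$, there is $R_c\in\GL_2(\Lambda)$ such that $[c]M=MR_c$. In particular, $R_c(\chi)L_{\chi^c}=L_\chi$ for every $\chi\neq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M_n=C^{-n}\cH_n$. Then
\[
M_{n+1}=\bigl(I+C^{-n-1}(\cC_{n+1}-C)C^n\bigr)M_n .
\]
On a closed disc of radius less than one, we have $|\Phi_{n+1}-p|\le|\omega_n|=O(p^{-n})$. Moreover $\|C^{-n}\|=p^n\|C^n\|$, and $C^n\to0$ because $a\in\varpi\cO$. So the first factor tends to $I$ uniformly on the disc, and $M_n$ converges. The stated values follow from $\cC_j(\chi)=C$ for $j>n$.

For (ii), put $R^{(n)}=\cH_n^{-1}\cdot[c]\cH_n$, with $R^{(0)}=I$. By \eqref{eq:frob},
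\[
R^{(n+1)}=\cC_1^{-1}\cdot[c]\cC_1+\cC_1^{-1}\,\varphi(R^{(n)}-I)\cdot[c]\cC_1 .
\]
Let $u=[c]\Phi_1/\Phi_1\in1+X\Lambda$. The first term equals $\left[\begin{smallmatrix}u&0\\a(1-u)&1\end{smallmatrix}\right]$. Since $\varphi(X)=X\Phi_1$ and $\Phi_1\cC_1^{-1}$ has entries in $\Lambda$, induction shows that $R^{(n)}\in I+X\,\mathrm{Mat}_2(\Lambda)$. This set is compact, so a subsequence converges to some $R_c$ in it. Passing to the limit in $[c]M_n=M_nR^{(n)}$ gives $[c]M=MR_c$. The last assertion holds because $L_\chi=\ker M(\chi)$.
\end{proof}

\begin{theorem}\label{thm:density}
Let $\Theta\in\cQ[x_1,x_2]$ be a non-zero homogeneous polynomial. Then, for almost all $\chi$, the specialization $\Theta(\chi)$ does not vanish on $L_\chi$.
\end{theorem}

\begin{proof}
Suppose the contrary. Replacing $\Theta$ by a factor and rescaling, we may assume that it is irreducible over $\cQ$ and has coefficients in $\Lambda$. Let $S$ be the infinite set of all $\chi\neq1$ such that $\Theta(\chi)$ vanishes on $L_\chi$.

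\emph{Step 1: $\Theta$ becomes constant after the change of basis $M$.} The set $S$ is stable under $\Gal(\Qpb/F_v)$. Hence it is stable under $\chi\mapsto\chi^c$ for some $c\in\Zp^\times$ of infinite order. By Lemma~\ref{lem:M}(ii), the form $([c]\Theta)(R_c^{-1}x)$ also vanishes on $L_\chi$ for $\chi\in S$. Its resultant with $\Theta$ has infinitely many zeros, so it is zero. As $\Theta$ is irreducible, the two forms are proportional over $\cQ$.

Consider $\tilde\Theta(y)=\Theta(M^{-1}y)$, which has coefficients in $F_v[[X]]$. We have
\[
([c]\tilde\Theta)(y)=([c]\Theta)(R_c^{-1}M^{-1}y),
\]
and this is proportional to $\tilde\Theta(y)$. The ratios of the coefficients of $\tilde\Theta$ are therefore fixed by $[c]$. An element of $F_v((X))$ fixed by $[c]$ is constant, since $[c]$ multiplies a leading term $X^j$ by $c^j$. We conclude that
\[
\Theta(x)=g\cdot\Theta_0(Mx)
\]
for some $g\in F_v((X))^\times$ and some form $\Theta_0$ of positive degree with coefficients in $F_v$.

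\emph{Step 2: a row combination of $M$ is proportional to a bounded vector.} Let the row vector $\lambda\ne0$ be a linear factor of $\Theta_0$, defined over a finite extension of $F_v$. Let $\cO'$ be the ring of integers of this extension, and put $\Lambda'=\cO'[[X]]$. Write $\lambda M=(\mu_1,\mu_2)$. Then $\Theta(\mu_2,-\mu_1)=0$.

If $\mu_1\neq0$, the meromorphic function $\mu_2/\mu_1$ is thus algebraic over $\Lambda$. So $b\mu_2/\mu_1$ is integral over $\Lambda$ for some non-zero $b\in\Lambda$. This function has no poles and is bounded by $1$ on the open disc, so it belongs to $\Lambda'$. In all cases, $\lambda M$ is proportional to a row vector $\mathbf f=(f_1,f_2)$ with coprime entries in $\Lambda'$.

\emph{Step 3: the line spanned by $\mathbf f$ is stable under Frobenius.} Put $t_n=\lambda C^{-n}(1,0)^{\mathsf T}$. If $\chi$ has order $p^n>1$, then $\lambda M(\chi)=t_nh_n(\chi)$. So $\mathbf f(\chi)$ is a multiple of $h_n(\chi)$ whenever $t_n\neq0$.

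The vector $(1,0)^{\mathsf T}$ is cyclic for $C$, so no two consecutive $t_n$ vanish. We also have $t_{n-1}-at_n+pt_{n+1}=0$. As $a\neq0$, the terms $t_{n-1}$ and $t_{n+1}$ cannot both vanish. Hence $t_nt_{n+1}\ne0$ for infinitely many $n$.

Take such an $n\geq 1$, and let $\chi$ have order $p^{n+1}$. By \eqref{eq:frob}, we have $h_{n+1}(\chi)=h_n(\chi^p)\cC_1(\chi)$. So $\mathbf f$ and $\varphi(\mathbf f)\cC_1$ are linearly dependent at $\chi$. This holds for infinitely many $\chi$, and therefore
\[
f_1\,\varphi(f_1)=f_2\bigl(a\,\varphi(f_1)-\Phi_1\,\varphi(f_2)\bigr).
\]
Reducing modulo the maximal ideal of $\cO'$, we obtain
\[
\bar f_1(X)\bar f_1(X^p)=-X^{p-1}\bar f_2(X)\bar f_2(X^p).
\]
The series $\bar f_1$ and $\bar f_2$ are not both zero, so neither is zero. Comparing orders of vanishing gives $(p+1)(\ord_X\bar f_1-\ord_X\bar f_2)=p-1$, which is impossible.
\end{proof}

Through $\Col$, the pairing $[\ ,\ ]$ becomes a non-degenerate Hermitian form $B(x,y)=x^{\mathsf T}By^\iota$ on $\cQ^2$.

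\begin{corollary}\label{cor:form}
Let $k_\infty'$ be a second totally ramified $\Zp$-extension of $\Qp$ whose Galois group is identified with $\Gamma$, and let $B'$ be the corresponding form. Then $B'=bB$ for some $b\in\cQ^\times$ with $b^\iota=b$.
\end{corollary}

\begin{proof}
For almost all $\chi$ and all $x\in L_\chi$, both row vectors $x^{\mathsf T}B(\chi)$ and $x^{\mathsf T}B'(\chi)$ annihilate the line $L_{\chi^{-1}}$. So the quadratic form $\det(x^{\mathsf T}B,\,x^{\mathsf T}B')$ vanishes on $L_\chi$. By Theorem~\ref{thm:density}, it is zero. Thus every non-zero row vector is an eigenvector of $B'B^{-1}$, and this matrix is a scalar $b$. Since both forms are Hermitian, $b^\iota=b$.
\end{proof}

\section{Selmer groups and isotropic subspaces}\label{sec:selmer}

We return to the global setting. By Hypothesis~\ref{hyp:split}, the preceding sections apply to each local tower $K_{\infty,\fp_i}/\Qp$, whose Galois group is $\Gamma$. Let $W_i$ be the corresponding Iwasawa cohomology group. Put $\bW=\bigoplus_iW_i$ and $\cW=\bW\otimes_\Lambda\cQ$. The Coleman maps give an identification
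\[
\cW=\cQ^2\otimes_\cQ\cQ^d .
\]
By Corollary~\ref{cor:form}, the sum of the local pairings takes the form $B\otimes\mathfrak h$, where
\begin{equation}\label{eq:h}
\mathfrak h(e,e')=\sum_{i=1}^db_i\,e_i\,(e_i')^\iota,\qquad b_i\in\cQ^\times,\quad b_i^\iota=b_i .
\end{equation}
For almost all $\chi$, the subspace of local points in $\bW_\chi$ is $L_\chi\otimes\Qpb^{\,d}$.

For a subspace $\mathcal U\subset\cW$, let $\mathcal U_\chi$ denote the span of the image of $\mathcal U\cap\bW$ in $\bW_\chi$. Any fixed basis of $\mathcal U$ specializes to a basis of $\mathcal U_\chi$ for almost all $\chi$.

We have $H^1(K_{n,w},V)=0$ for every place $w\nmid p$. So the Bloch--Kato Selmer group $H^1_f(K_n,V)$ consists of the classes in $H^1(G_\Sigma(K_n),V)$ that come from local points at every $\fp_i$. Its image in $H^1(K_n,A[v^\infty])$ is the maximal divisible subgroup of $\Sel_v(A/K_n)$. If $\chi$ factors through $\Gal(K_n/K)$, we put $\Sel_\chi=H^1_f(K_n,V)_\chi$, which does not depend on $n$. Let $\loc$ denote localization at the primes above $p$.

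\begin{lemma}\label{lem:lagr}
The $\cQ$-span $\cL\subset\cW$ of $\loc(\bH^1)$ has dimension $d$ and is its own orthogonal complement. For almost all $\chi$, there is a surjection
\[
\loc:\Sel_\chi\longrightarrow\cL_\chi\cap\bigl(L_\chi\otimes\Qpb^{\,d}\bigr)
\]
whose kernel has dimension $r$.
\end{lemma}

\begin{proof}
There are exact sequences
\[
0\longrightarrow\bH^1/\omega_n\longrightarrow H^1(G_\Sigma(K_n),T)\longrightarrow\bH^2[\omega_n]\longrightarrow0,
\]
and $\bH^1$ and $\bH^2$ are finitely generated. So for almost all $\chi$, and any $n$ such that $\chi$ factors through $\Gal(K_n/K)$, we have $H^1(G_\Sigma(K_n),V)_\chi=\bH^1_\chi$. Moreover, this space has dimension $\rank_\Lambda\bH^1$, and its localization is $\cL_\chi$.

By Poitou--Tate duality, $\cL_\chi$ and $\cL_{\chi^{-1}}$ are exact annihilators of each other for almost all $\chi$. It follows that $\dim\cL=d$ and that $\cL$ is totally isotropic. The global Euler characteristic formula gives $\rank_\Lambda\bH^1=d+r$, which proves the last assertion.
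\end{proof}

For $x=(x_1,x_2)$, define a linear map
\[
\theta_x:\cL\longrightarrow\cQ^d
\]
by restricting the map $w\otimes e\mapsto\det(x,w)\,e$. For $x\neq0$, its kernel is $\cL\cap(x\otimes\cQ^d)$. In a fixed basis of $\cL$, the map $\theta_x$ is a $d\times d$ matrix of linear forms in $x$.

\begin{definition}
We define $s$ by requiring that this matrix have rank $d-s$ over $\cQ(x_1,x_2)$.
\end{definition}

\begin{theorem}\label{thm:iso}
There is a subspace $E\subset\cQ^d$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $E$ is totally isotropic for $\mathfrak h$. We have $s\le\dim E\le d/2$, and $E=0$ if $s=0$.
\item For almost all $\chi$, the space $\loc(\Sel_\chi)$ has dimension $s$ and is contained in $(\cQ^2\otimes E)_\chi$.
\item $\dim\bigl(\cL\cap(\cQ^2\otimes E)\bigr)\le s+\dim E$.
\item If $g\in\GL_d(\cQ)$ and $1\otimes g$ preserves $\cL$, then $g$ preserves $E$.
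\end{enumerate}
\end{theorem}

\begin{proof}
Choose a non-zero minor $\Theta(x)$ of $\theta_x$ of size $d-s$. Cramer's rule provides $z_1(x),\dots,z_s(x)\in\cL\otimes\cQ[x_1,x_2]$ that are killed by $\theta_x$, and that form a basis of its kernel under every specialization for which $\Theta\ne0$. Write $z_j=(z_j',z_j'')$ with $z_j',z_j''\in\cQ[x_1,x_2]^d$. The equation $\theta_xz_j=0$ reads $x_1z_j''=x_2z_j'$. Hence
\[
z_j(x)=x\otimes\epsilon_j(x),\qquad \epsilon_j(x)\in\cQ[x_1,x_2]^d .
\]
Let $E$ be the span of the coefficients of the polynomials $\epsilon_j$. Equivalently, $E$ is the sum of the $s$-dimensional spaces $\{e:x\otimes e\in\cL\}$, taken over the $x\in\cQ^2$ with $\Theta(x)\neq0$. The second description gives (iv). It also shows that $\dim E\ge s$, and that $E=0$ if $s=0$.

Since $\cL$ is totally isotropic, we have
\[
B(x,y)\cdot\mathfrak h\bigl(\epsilon_j(x),\epsilon_k(y)\bigr)=0\qquad\text{for all }x,y\in\QQ^2 .
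\]
The involution $\iota$ fixes $\QQ$, so both factors are polynomials in $(x,y)$ with coefficients in $\cQ$. The first is non-zero, and so the second vanishes identically. Comparing coefficients shows that $E$ is totally isotropic. As $\mathfrak h$ is non-degenerate, $\dim E\le d/2$. This proves (i).

Let $x_\chi$ span $L_\chi$. By Theorem~\ref{thm:density}, $\Theta(\chi)$ does not vanish at $x_\chi$ for almost all $\chi$. The specializations of the vectors $x\otimes\epsilon_j(x)$ at $(\chi,x_\chi)$ then form a basis of $\cL_\chi\cap(L_\chi\otimes\Qpb^{\,d})$. Together with Lemma~\ref{lem:lagr}, this gives (ii).

Finally, take $x\in\cQ^2$ with $\Theta(x)\ne0$. Then $\theta_x$ maps $\cL\cap(\cQ^2\otimes E)$ into $E$, and its kernel has dimension $s$. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

Let $s$ and $E$ be as above, and put
\[
t=d-\dim\bigl(\cL\cap(\cQ^2\otimes E)\bigr).
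\]
By Theorem~\ref{thm:iso}, we have $0\le s\le d/2$ and $t\ge d-\lfloor d/2\rfloor-s=\lceil d/2\rceil-s$. If $s=0$, then $t=d$.

\subsection{The Selmer coranks}
The corank of $\Sel_v(A/K_n)$ is the sum of $\dim\Sel_\chi$ over the $p^n$ characters of $\Gal(K_n/K)$. By Lemma~\ref{lem:lagr} and Theorem~\ref{thm:iso}(ii), we have $\dim\Sel_\chi=r+s$ for almost all $\chi$. This proves Theorem~\ref{thmA}(i).

\subsection{The Tate--Shafarevich groups}
Let $\cX$ be the Pontryagin dual of $\Sel_v(A/K_\infty)$. It is a finitely generated $\Lambda$-module. By \eqref{eq:notors}, restriction gives an isomorphism
\begin{equation}\label{eq:res}
H^1(K_n,A[v^\infty])\cong H^1(K_\infty,A[v^\infty])[\omega_n].
\end{equation}
We may therefore regard $\Sel_v(A/K_n)$ and its maximal divisible subgroup $D_n$ as subgroups of $\Sel_v(A/K_\infty)$. Note that $\Sel_v(A/K_n)/D_n=\Sha_n$.

\begin{prop}\label{prop:Z}
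There are a submodule $Z\subset\cX$ of rank $t$ and an integer $n_1$ such that $\cX/Z$ is torsion-free and $\omega_{n_1}Z$ annihilates every $D_n$.
\end{prop}

\begin{proof}
Poitou--Tate duality gives exact sequences of compact modules
\[
H^1(G_\Sigma(K_n),T)\longrightarrow\bigoplus_{i=1}^d\frac{H^1(K_{n,\fp_i},T)}{H^1_f(K_{n,\fp_i},T)}\longrightarrow\Sel_v(A/K_n)^\vee .
\]
By Proposition~\ref{prop:trace}(i), their inverse limit is an exact sequence
\[
\bH^1\longrightarrow\bW\xrightarrow{\ j\ }\cX .
\]
Let $\mathcal N\subset\cW$ be the orthogonal complement of $\cQ^2\otimes E$, and put $Z_0=j(\mathcal N\cap\bW)$. Since $\cL=\cL^\perp$, we have
\[
\rank Z_0=\dim(\mathcal N+\cL)-d=d-\dim\bigl(\cL\cap(\cQ^2\otimes E)\bigr)=t .
\]

Choose $n_0$ such that Theorem~\ref{thm:iso}(ii) holds for all $\chi$ of order greater than $p^{n_0}$. Let $z\in\omega_{n_0}(\mathcal N\cap\bW)$. Its image in $\bW_\chi$ is zero if $\chi$ has order at most $p^{n_0}$, and it is orthogonal to $\loc(\Sel_{\chi^{-1}})$ otherwise. So $z_n$ is orthogonal to $\loc H^1_f(K_n,V)$ for every $n$. In other words, $\omega_{n_0}Z_0$ annihilates every $D_n$.

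Let $Z$ be the preimage in $\cX$ of the torsion submodule of $\cX/Z_0$. Choose a non-zero $g\in\Lambda$ with $gZ\subset\omega_{n_0}Z_0$. Choose $n_1$ such that every character at which $g$ vanishes has order at most $p^{n_1}$. The image of $Z$ in $D_n^\vee$ is an $\cO$-torsion-free module killed by $g$ and by $\omega_n$. It is therefore killed by $\omega_{n_1}$.
\end{proof}

The image of $A(K_n)\otimes_{\cO_F}F_v/\cO$ is contained in $D_n$. Hence $\omega_{n_1}Z$ is contained in the dual of $\Sha(A/K_\infty)[v^\infty]$. This proves the first assertion of Theorem~\ref{thmA}(ii).

For the second assertion, let $\mathcal S_n=\Sel_v(A/K_\infty)[\fa_n]$, where $\fa_n=(\varpi,X^{q_n})$. The ideal $\fa_n$ is stable under $\iota$, so the dual of $\mathcal S_n$ is $\cX/\fa_n\cX$.

\begin{lemma}\label{lem:descent}
The codimension of $\mathcal S_n\cap\Sel_v(A/K_n)$ in $\mathcal S_n$ is bounded independently of $n$.
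\end{lemma}

\begin{proof}
Since $\omega_n\in\fa_n$, every class in $\mathcal S_n$ descends to $K_n$ by \eqref{eq:res}. At each $\fp_i$, the local restriction map is injective by \eqref{eq:notors}. So the descended class satisfies the Selmer condition at $\fp_i$, by Corollary~\ref{cor:kummer}.

At a place $w\nmid p$, its localization lies in the $\varpi$-torsion of
\[
H^1\bigl(K_{\infty,w}/K_{n,w},\,A(K_{\infty,w})[v^\infty]\bigr).
\]
This group is a subquotient of $A[v^\infty]$, so its $\varpi$-torsion has dimension at most two. The group is zero if $w$ splits completely in $K_\infty$. It is also zero if $w$ is a finite place of good reduction, because $H^1_{\rm ur}(K_{n,w},A[v^\infty])=0$. The remaining places lie above the finitely decomposed places of $\Sigma$, and their number is bounded.
\end{proof}

We have $\dim_\FF\cX/\fa_n\cX\ge q_n\rank\cX$. The module $\cX/Z$ is torsion-free, so its reduction modulo $\varpi$ has rank $\rank\cX-t$ over $\FF[[X]]$. It follows that
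\[
\dim_\FF(\cX/Z)/\fa_n(\cX/Z)=q_n(\rank\cX-t)+O(1).
\]
So the image of $Z$ in $\cX/\fa_n\cX$ has dimension at least $tq_n-O(1)$. The same is true of the image of $\omega_{n_1}Z$, since $Z/(\varpi,\omega_{n_1})Z$ is finite. By Proposition~\ref{prop:Z}, this image annihilates $\mathcal S_n\cap D_n$. Hence
\[
\dim_\FF\mathcal S_n/(\mathcal S_n\cap D_n)\ge tq_n-O(1).
\]
By Lemma~\ref{lem:descent}, a subspace of bounded codimension in this quotient embeds in $\Sel_v(A/K_n)/D_n=\Sha_n$. This completes the proof of Theorem~\ref{thmA}(ii).

\subsection{The Mordell--Weil ranks}
Since we do not know that $r=0$, we need a transcendence result to pass from local to global points. Results of the following kind are proved by Burungale, Skinner and Wan \cite{BSW26}; we give the short deduction.

\begin{lemma}\label{lem:log}
Let $L$ be a number field and $\mathfrak P\mid p$ a prime of $L$. If the Kummer image of $P\in A(L)$ in $H^1(L_{\mathfrak P},V)$ is zero, then $P$ is a torsion point.
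\end{lemma}

\begin{proof}
Choose an embedding $\overline\QQ\subset\Qpb$ inducing $\mathfrak P$, and an embedding $\sigma:F\to\overline\QQ$ that then induces $v$. The invariant differentials on $A_{\overline\QQ}$ on which $\cO_F$ acts through $\sigma$ form a line. Let $\eta$ span it. By assumption, the $v$-component of $\log_AP$ vanishes, so $\eta(\log_AP)=0$.

Suppose that $P$ has infinite order. By Theorem~\ref{thm:ast}, $\eta$ vanishes on a non-zero abelian subvariety of $A_{\overline\QQ}$. It then vanishes on the sum $A'$ of the images of this subvariety under $\cO_F$. Now $H^1(A'(\mathbb C),\QQ)$ is a non-zero $F$-vector space, so the $\sigma$-eigenspace of $H^1(A'(\mathbb C),\mathbb C)$ is non-zero. As $F$ is totally real, this eigenspace is stable under complex conjugation. Hence it contains a non-zero holomorphic form. Restriction of invariant differentials from $A$ to $A'$ is surjective, so this form is a multiple of $\eta|_{A'}=0$. This is a contradiction.
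\end{proof}

Suppose that $s=0$. By Theorem~\ref{thm:iso}(ii), there is $n_0$ such that $\omega_{n_0}$ kills $\loc H^1_f(K_n,V)$ for every $n$. Lemma~\ref{lem:log} shows that
\begin{equation}\label{eq:tors}
(\gamma^{p^{n_0}}-1)A(K_\infty)\subset A(K_\infty)_{\rm tors}.
\end{equation}
Thus $A(K_\infty)\otimes\QQ=A(K_{n_0})\otimes\QQ$, which proves Theorem~\ref{thmA}(iii).

If $d$ is odd, then $s\le(d-1)/2$, and so $t\ge1$. This gives the final assertion of Theorem~\ref{thmA}. \qed

\section{Proof of Theorem \ref{thmB}}\label{sec:B}

Let $K$ and $K_\infty$ be as in Theorem~\ref{thmB}, and put $\cG=\Gal(K/\QQ)$. Hypothesis~\ref{hyp:split} holds, and $\Gal(K_\infty/\QQ)=\cG\times\Gamma$. Let $y\mapsto y^*$ be the anti-involution of $F_v[\cG]$ induced by $g\mapsto g^{-1}$. Let $\varepsilon\in\QQ[\cG]$ be the central idempotent that cuts out the irreducible representations of dimension greater than one.

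\begin{lemma}\label{lem:aniso}
If $y\in\varepsilon F_v[\cG]$ satisfies $yy^*=0$, then $y=0$.
\end{lemma}

\begin{proof}
We may assume that $m>2$, as otherwise $\cG$ is abelian and $\varepsilon=0$. Let $F'=F_v(\mu_m)$, and let $F^+$ be the fixed field of the automorphism that inverts $\mu_m$. Then $F'/F^+$ is a quadratic field extension.

Every irreducible representation of $\cG=H\rtimes\langle\tau\rangle$ of dimension greater than one is induced from a character $\psi:H\to\mu_m$. It is realized on the $F^+$-vector space $F'$, with $H$ acting through $\psi$ and $\tau$ acting by conjugation. This action preserves the norm form, so $y^*$ acts as the adjoint of $y$.

If $yy^*=0$, then $y^*u$ has norm zero for every $u\in F'$. The norm form is anisotropic, so $y^*$ acts as zero on $F'$, and so does $y$. This holds for every representation cut out by $\varepsilon$. Hence $y=0$.
\end{proof}

\begin{prop}\label{prop:s0}
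We have $s=0$.
\end{prop}

\begin{proof}
Each local tower $K_{\infty,\fp_i}$ is canonically the cyclotomic $\Zp$-extension of $\Qp$, with the same identification of its Galois group with $\Gamma$. We use the same local points $d_n$ for all $i$. We may then take $b_i=1$ for every $i$ in \eqref{eq:h}.

The group $\cG$ permutes the primes $\fp_i$ simply transitively. So $\cW=\cQ^2\otimes\cQ[\cG]$, where $\cG$ acts by left multiplication on the second factor, and the elements of $\cG$ form an orthonormal basis for $\mathfrak h$. The subspace $\cL$ is stable under $\cG$. By Theorem~\ref{thm:iso}(i) and (iv), $E$ and $\varepsilon E$ are totally isotropic left ideals of $\cQ[\cG]$.

Let $\mathcal R$ be the localization of $\Lambda$ at the prime $(X)$. It is a discrete valuation ring, stable under $\iota$, and $\iota$ acts trivially on its residue field $F_v$. Let $J$ be the reduction of $\varepsilon E\cap\mathcal R[\cG]$ modulo $X$. Then $J$ is a left ideal of $\varepsilon F_v[\cG]$ with $\dim_{F_v}J=\dim_\cQ\varepsilon E$. It is totally isotropic for the bilinear form on $F_v[\cG]$ that makes $\cG$ orthonormal.

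Let $y\in J$. The coefficient of $g$ in $yy^*$ is the inner product of $g^{-1}y$ and $y$, which is zero. By Lemma~\ref{lem:aniso}, $y=0$. So $\varepsilon E=0$, and Theorem~\ref{thm:iso}(ii) gives $\loc(\varepsilon\Sel_\chi)=0$ for almost all $\chi$.

It remains to treat the one-dimensional characters $\psi$ of $\cG$. By Rohrlich's theorem \cite{Roh84}, the central values of the twists of the conjugates of $f$ by $\psi\chi$ are non-zero for almost all $\chi$. By Kato's theorem \cite[Theorem~14.2]{Kat04}, the corresponding parts of the Selmer group are then finite. So $(1-\varepsilon)\Sel_\chi=0$ for almost all $\chi$.

We have shown that $\loc(\Sel_\chi)=0$ for almost all $\chi$. By Theorem~\ref{thm:iso}(ii), $s=0$.
\end{proof}

The bound on $\Sha_n$ now follows from Theorem~\ref{thmA}(ii) and (iii). The group $A(K_\infty)_{\rm tors}$ is finite by a theorem of Ribet \cite{Rib81}. By \eqref{eq:tors}, multiplication by its order maps $A(K_\infty)$ into the finitely generated group $A(K_{n_0})$, with finite kernel. Hence $A(K_\infty)$ is finitely generated, and Theorem~\ref{thmB} is proved. \qed

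\appendix
\section{Honda theory and the analytic subgroup theorem}\label{app}

\begin{theorem}[Honda, Hazewinkel, Fontaine]\label{thm:honda}
Let $a\in\varpi\cO$. There is a commutative formal group $\cF$ of finite height over $\Zp$, with an action of $\cO$ and an $\cO$-linear identification of its tangent space with $\cO$, that has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The logarithm identifies $\cF(Y\Zp[[Y]])$ with the set of $g\in YF_v[[Y]]$ such that
\[
p\,g(Y)-a\,g(Y^p)+g(Y^{p^2})\in p\cO[[Y]].
\]
\item The rational contravariant Dieudonn\'e module of $\cF$ is $F_v[x]/(x^2-ax+p)$. Frobenius acts on it as multiplication by $x$, and the Hodge filtration is $F_v\cdot1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a $\Zp$-basis of $\cO$, so that $a$ becomes a matrix. Take for $\cF$ the formal group of Honda type $p-ax+x^2$. Its existence and the action of $\cO$ are given by \cite[Theorems~2 and~3]{Hon70}. Assertion (i) is the functional equation lemma \cite[\S10.2]{Haz78}. Assertion (ii) is the description of the Dieudonn\'e module in terms of the Honda type \cite[Chapter~V, \S2]{Fon77}.
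\end{proof}

\begin{theorem}[$p$-adic analytic subgroup theorem]\label{thm:ast}
Let $\mathcal A$ be an abelian variety over $\overline\QQ\subset\Qpb$, and let $\mathfrak v\subset\operatorname{Lie}\mathcal A$ be a $\overline\QQ$-subspace. Suppose that $P\in\mathcal A(\overline\QQ)$ has infinite order and that $\log_{\mathcal A}P\in\mathfrak v\otimes\Qpb$. Then $\mathfrak v$ contains the Lie algebra of a non-zero abelian subvariety of $\mathcal A$.
\end{theorem}

\begin{proof}
See \cite{Mat10} or \cite{FP15}.
\end{proof}

\end{document}
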